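# The cohomology of GLₙ(ℤ) in terms of cusp forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rational cohomology of $GL_n(\mathbb Z)$ and $SL_n(\mathbb Z)$, for every $n$ and every algebraic coefficient system, in terms of level one cusp forms. Each cuspidal support contributes the cohomology of an explicit finite complex. $L$-functions enter only through the vanishing or non-vanishing of central Rankin–Selberg values. As an application we compute the first three cohomology groups of $SL_n(\mathbb Z)$ below the Church–Farb–Putman vanishing range. It follows that the motivic Lie algebra of $\mathbb Z$ is the whole primitive part of $\bigoplus_g W_0H^{2g}_c(\mathcal A_g)$.

## 1. Introduction

Let $V_\lambda$ be the irreducible representation of $GL_n$ with highest weight $\lambda_1\ge\dots\ge\lambda_n$. A central aim of Harder's theory of Eisenstein cohomology is to express $H^*(GL_n(\mathbb Z),V_\lambda)$ through cusp forms on $GL_d$, $d\le n$, and their $L$-values. We do this for all $n$ and $\lambda$. This also covers $SL_n(\mathbb Z)$, since
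$$H^*(SL_n(\mathbb Z),V)=H^*(GL_n(\mathbb Z),V)\oplus H^*(GL_n(\mathbb Z),V\otimes\det).$$

### Previous results

- For $n=3$ and all $\lambda$, the answer is due to Bajpai, Harder, Horozov and Moya Giusti [BHHM]. For $n=4$, Horozov [H2] finds the Eisenstein cohomology for symmetric powers, and conditionally for some other weights.
- For general $n$, Franke [F1] constructed a spectral sequence from Eisenstein series and showed that it degenerates for regular $\lambda$. For trivial coefficients he computed the summand with the Hecke eigenvalues of the constant function [F2].
- With trivial coefficients, Voronoi computations give everything for $n\le7$ [EGS]. Grbac and Grobner [GG] used the classification in [CL] to restrict the cuspidal supports, and constructed classes just beyond the stable range.
- Deng [D] proved the Church–Farb–Putman conjecture: $H^{\binom n2-i}(SL_n(\mathbb Z),\mathbb Q)=0$ for $i<n-1$. Beyond this range there are lower bounds by Brown, Chan, Galatius and Payne [BCGP] and by Brown, Panzer and Portner [BPP].

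### The complex

All cuspidal representations $\pi$ of $GL_d(\mathbb A_{\mathbb Q})$ below are unramified at every prime, but need not be unitary. The *weights* of $\pi$ are the $d$ entries of the infinitesimal character of $\pi_\infty$. Their mean $c$ is the *centre* of $\pi$. The twist $\pi^\circ=\pi|\det|^{-c}$ has trivial central character. All $L$-functions are completed.

A *support* for $\lambda$ is a set $\varphi=\{\pi_1,\dots,\pi_r\}$ of cuspidal representations, of degrees $d_i$ and centres $c_i$, whose weights partition the set
$$\{\lambda_j+\tfrac{n+1}2-j:1\le j\le n\}.$$
There are finitely many supports. By purity [C, Lemme 4.9], the weights of $\pi_i$ are symmetric about $c_i\in\frac12\mathbb Z$. Call the intervals $[2c_i-a,a]$, for the weights $a>c_i$, the *arcs* of $\pi_i$. Then $\pi_{i,\infty}$ is essentially tempered. It is induced from one discrete series of $GL_2(\mathbb R)$ for each arc and, if $d_i$ is odd, one character.

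**Chains.** A *chain* is a maximal subset of $\varphi$ of the form $\{\pi,\pi|\det|,\dots,\pi|\det|^{k-1}\}$. Number $\varphi$ by listing the chains in order of increasing lowest centre, each chain in increasing order. Ties are broken arbitrarily.

A *link* is a pair $\{i-1,i\}$ inside a chain. We label it by $i$, so the links form a set $E\subset\{2,\dots,r\}$. A subset $S\subset E$ divides $\varphi$ into $r-|S|$ *segments*, the maximal subsets connected by links of $S$.

**Numerical data.** An *inversion* is a pair consisting of a weight $a$ of $\pi_i$ and a weight $b$ of $\pi_j$, with $i<j$ and $a>b$. Put
$$\ell(\varphi)=\sum_i\lfloor d_i^2/4\rfloor+\#\{\text{inversions}\}.$$
Put $\varepsilon_i=0$ for even $d_i$. For odd $d_i$ define $\varepsilon_i\in\{0,1\}$ by
$$\varepsilon_i\equiv \tfrac{n+d_i}2-c_i+1+d_1+\dots+d_{i-1}\pmod 2 .$$
This is constant on each chain.

Call a pair $\{i,j\}$ *resonant* if $|c_i-c_j|=\frac12$ and $L(\frac12,\pi_i^\circ\times\pi_j^{\circ\vee})=0$. Let $\rho(\Delta,\Delta')$ be the number of resonant pairs joining two segments $\Delta,\Delta'$. Summing over unordered pairs of segments of $S$, put
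$$\nu(S)=\sum\lfloor\rho(\Delta,\Delta')/2\rfloor .$$

**Graded spaces.** Let $\Delta$ be a segment with $k$ members, of degree $d$ and parity $\varepsilon$. Take the exterior algebra on the following generators:

- $\alpha_1,\dots,\alpha_{\lceil d/2\rceil-1}$, of degree $1$;
- $\beta_{\kappa,j}$, of degree $2j-1$, for $1\le\kappa\le\lfloor d/2\rfloor$ and $2\le j\le k$;
- if $d$ is odd, $\gamma_j$, of degree $2j-1$, for odd $j$ with $3\le j\le k$.

If $\varepsilon=0$, let $A(\Delta)$ be this algebra. If $\varepsilon=1$, let $A(\Delta)$ be zero for odd $k$, and for even $k$ the free module over this algebra on a generator $\mathrm{Pf}_k$ of degree $k$.

Let $A_S$ be the graded tensor product of the $A(\Delta)$ over the segments of $S$. Removing $e\in S$ cuts one segment in two. Define $\mathrm{cut}_e:A_S\to A_{S\setminus e}$ multiplicatively on that factor by
$$\xi\mapsto\xi\otimes1+1\otimes\xi\quad(\xi=\alpha,\beta,\gamma),\qquad \mathrm{Pf}_{k'+k''}\mapsto \mathrm{Pf}_{k'}\otimes \mathrm{Pf}_{k''}.$$
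A generator that does not exist is read as $0$.

Finally, let $\eta_1,\dots,\eta_r$ be anticommuting symbols of degree $1$, and put $\eta_S=\bigwedge_{i\notin S}\eta_i$. Define
$$\mathcal K(\varphi)=\bigoplus_{S\subset E}\eta_S\otimes A_S,\qquad 
\partial(\eta_S\otimes a)=\sum_{\substack{e\in S\\ \nu(S\setminus e)=\nu(S)}}(\eta_e\wedge\eta_S)\otimes \mathrm{cut}_e(a).$$
We have $\partial^2=0$ because $\nu$ is monotone (Lemma 3).

### Results

Put $D=n(n+1)/2$.

**Theorem A.** *For all $n$, $\lambda$ and $q$,*
$$H^q(GL_n(\mathbb Z),V_\lambda)\otimes\mathbb C\;\cong\;\bigoplus_\varphi H^{D-\ell(\varphi)-q}(\mathcal K(\varphi))^\vee ,$$
*where $\varphi$ runs over the supports for $\lambda$. The term $\varphi$ is the summand with cuspidal support $\{\pi_i^\vee\}$.*

The introduction of [BHHM] quotes Harder's remark, about ghost classes for $GL_3$, that the order of vanishing of the $L$-values plays no role but that this may change in higher rank. For Betti numbers, Theorem A shows that it never does.

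**Theorem B.** *If $\nu(E)=0$, the Poincaré polynomial of $H^*(\mathcal K(\varphi))$ is a product over the chains. A chain of length $k$, degree $d$ and parity $\varepsilon$ contributes the coefficient of $s^k$ in*
$$\frac{1+u\tau}{1-uQ},\qquad Q=(1-\tau)\Big(1+\sum_{j\ge1}a_j(u)s^j\Big)-1 .$$
*Here $a_j(u)$ is the Poincaré polynomial of $A(\Delta)$ for a segment of length $j$ with the same $d$ and $\varepsilon$. Also $\tau=s$ if $\varepsilon=0$, and $\tau=s^2u^2$ if $\varepsilon=1$.*

Let $\delta_n$ be the number of compositions of $n$ into odd parts $\ge3$, so that $\sum\delta_ns^n=(1-s^2)/(1-s^2-s^3)$.

**Theorem C.** *For $n\ge3$,*
$$\dim H^{\binom n2-i}(SL_n(\mathbb Z),\mathbb Q)=\begin{cases}0&i\le n-2,\\ \delta_{n-1}&i=n-1,\\ \delta_n&i=n,\\ 0&i=n+1,\ n\ne6,\\ 1&i=n+1,\ n=6.\end{cases}$$

The first line is Deng's theorem. For general $n$ the other lines are new.

Let $\mathcal A_g$ be the moduli space of principally polarized abelian varieties. In [BPP], the tensor algebra on classes $\omega^5,\omega^9,\dots$, of genus $3,5,\dots$, is embedded in the Hopf algebra $\bigoplus_gW_0H_c^{2g}(\mathcal A_g,\mathbb R)$. Surjectivity, the other half of [BCGP, Question 1.17], is left open there.

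**Corollary D.** *This embedding is an isomorphism. The primitive elements therefore form the motivic Lie algebra of $\mathbb Z$, tensored with $\mathbb R$. Moreover $W_0H_c^{2g+1}(\mathcal A_g)=0$ for all $g$.*

The cusp forms and their central values are inputs to Theorem A, and we do not determine them. We do not treat ghost classes, torsion or higher level. Theorems A–C use only published results. Corollary D also uses the preprints [BCGP] and [BPP].

**Method.** We identify the dual of a space of automorphic forms with a lattice over a power series ring (§2). We describe this lattice by explicit ideals (§3) and move it to a smaller real group (§4). There an extra grading forces all higher differentials to vanish (§5). For a single chain of characters, $\mathcal K(\varphi)$ is a form of Franke's complex of compact duals [F2], which was our model.

## 2. Automorphic forms as a lattice

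Fix $\varphi$. Put $G=GL_n(\mathbb R)$, $K=O(n)$ and $R=\mathbb C[[x_1,\dots,x_r]]$. We use the coordinates
$$y_i=x_i-x_{i-1}\quad(i\in E),\qquad y_i=x_i\quad(i\notin E).$$
For $S\subset E$ write $y^S=\prod_{e\in S}y_e$. Let $(y_S)$ be the ideal generated by the $y_e$ with $e\in S$, and let $R^S=\mathbb C[[y_i:i\notin S]]\subset R$.

For an ordering $w$ of $\varphi$, let $I_w(x)$ be the normalized induction of the $\pi_{i,\infty}|\det|^{x_i}$, taken in that order. In the compact picture this family gives a $(\mathfrak g,K)$-module $I_w$ over $R$. Write $I$ for the module of the ordering $1,\dots,r$. Let $w_S$ be obtained from this ordering by reversing each segment of $S$. Let $w_+$ be an ordering by increasing centres.

We use four standard facts.

**(F1)** ([F1, Theorem 18], [FS, Theorems 1.4 and 2.3].) We have
$$H^*(GL_n(\mathbb Z),V_\lambda)\otimes\mathbb C=\bigoplus_\varphi H^*(\mathfrak g,K;\mathscr A_\varphi\otimes V_\lambda).$$
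Here $\mathscr A_\varphi$ is spanned by the Taylor coefficients at $x=0$, after clearing poles, of the level one Eisenstein series induced from the $\pi_i^\vee|\det|^{-x_i}$ in the order $w_+$. We keep the centre of $G$. This adjoins the powers of $\log|\det|$ and does not change the cohomology.

**(F2)** ([MW2, I.3.4, II.1.7, IV.1].) An automorphic form is determined by the cuspidal components of its constant terms. For a cuspidal Eisenstein series these components are given by the global intertwining operators, one for each ordering, and they determine its poles.

**(F3)** ([A, Theorem 2.1], [MW1, Part I].) The normalized operators $N_{w',w}:I_w(x)\to I_{w'}(x)$ are rational on each $K$-type, transitive, and compatible with induction. If $c_j\ge c_i$, the operator $\pi_{j,\infty}\times\pi_{i,\infty}\to\pi_{i,\infty}\times\pi_{j,\infty}$ is holomorphic and nonzero at $x=0$. The operator that takes a segment from decreasing to increasing order has irreducible image, the Langlands quotient.

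**(F4)** ([MW1, Appendice], [Sh].) Let $\sigma,\sigma'$ be among the $\pi_i^\circ$. Then $L(s,\sigma\times\sigma'^\vee)$ is holomorphic, except for simple poles at $0$ and $1$ when $\sigma\cong\sigma'$. It has no zero at $s=0$ or at any real $s\ge1$.

An ordering *reverses* a pair if it puts the member with strictly larger centre first. Two distinct chains *overlap* if the closed intervals spanned by their centres meet. Given $w$, let $\bar w$ list the chains in our fixed order, with each chain ordered internally as in $w$. Write $N_w$ for the normalized operator from $I_w$ to $I$.

**Lemma 1.** *The operators $N_{\bar w,w}$ and $N_w$ are defined over $R$. If $w$ reverses no pair lying in two distinct non-overlapping chains, then $N_{\bar w,w}$ is invertible. If $w$ reverses a link $e$, then $N_w$ factors through $N_{w_{\{e\}}}$ over $R$.*

*Proof.* The weights of a chain form $d$ strings of consecutive numbers, and different strings span disjoint real intervals. Slide the centres of members of two chains continuously over their ranges. No two weights cross during this motion.

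If the chains overlap, we can make the two centres equal. So their degrees are not both odd, their arcs are nested, and a middle weight lies inside every arc of the other representation.

By Speh's criterion [M, Theorem 10b], the product of two discrete series with nested arcs is irreducible. So is the product of a discrete series and a character whose weight lies inside its arc. By (F3) and Nakayama's lemma, exchanging adjacent members of overlapping chains is therefore an isomorphism over $R$. (Compare the balanced case in [HR].)

Now sort $w$ into $\bar w$, and then into $1,\dots,r$, by adjacent exchanges. Each exchange is either of the kind just treated, or it corrects a reversed pair and is holomorphic by (F3). A reversed link can be corrected last. ∎

For a resonant pair $v=\{i<j\}$, let $m_v$ be the order of the central zero and put $f_v=(x_j-x_i)^{m_v}$. The number $m_v$ depends only on the two chains. For a set $U$ of resonant pairs put $f_U=\prod_{v\in U}f_v$.

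Let $S(w)$ and $U(w)$ be the sets of links and of resonant pairs reversed by $w$. Put
$$g_w=y^{E\setminus S(w)}f_{U(w)},\qquad \mathcal M=\sum_w g_wN_w(I_w)\subset I,\qquad W=V_\lambda^\vee\otimes\operatorname{sgn}(\det)^{n+1}.$$

**Proposition 2.** *$H^q(\mathfrak g,K;\mathscr A_\varphi\otimes V_\lambda)$ is the continuous dual of $H^{D-q}(\mathfrak g,K;\mathcal M\otimes W)$.*

*Proof.* Write $Z^*$ for the $K$-finite continuous dual of a module $Z$ whose $K$-multiplicity spaces are finitely generated over $R$. This duality is exact, and $I_w^*$ is the space of Taylor coefficients of the contragredient family.

By the Gindikin–Karpelevich formula, the transpose of the global operator for $w$ is a nonzero constant times
$$N_{w_+,w}\cdot\prod\frac{L(c_j-c_i+x_j-x_i,\ \pi_j^\circ\times\pi_i^{\circ\vee})}{L(1+c_j-c_i+x_j-x_i,\ \pi_j^\circ\times\pi_i^{\circ\vee})}.$$
The product is over pairs with $i$ before $j$ in $w_+$ and $j$ before $i$ in $w$, so $c_j\ge c_i$.

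By (F4), each factor is a unit of $R$, except that a link $e$ gives a unit times $y_e^{-1}$ and a resonant pair $v$ gives a unit times $f_v$. Thus $y^E$ clears all poles, and $y^E$ times the product is $g_w$ up to a unit.

By (F1) and (F2) we get maps
$$I_{w_+}^*\twoheadrightarrow\mathscr A_\varphi\hookrightarrow\bigoplus_wI_w^*.$$
The components for different $w$ are independent because the $\pi_i$ are pairwise distinct. Up to units, the composite is dual to $\sum_w g_wN_{w_+,w}$. Since $N_{w_+}$ is invertible by Lemma 1, we get $\mathscr A_\varphi\cong\mathcal M^*$.

Now apply Poincaré duality to the relative cochain complexes. Here $\dim\mathfrak g/\mathfrak k=D$, and $K$ acts on $\bigwedge^D(\mathfrak g/\mathfrak k)$ by $\det^{n+1}$. ∎

## 3. A family of ideals

For $S\subset E$, let $\Gamma_S$ be the graph whose vertices are the resonant pairs. Join $v$ and $v'$ by an edge labelled $e$ if they share one member and their other two members form the link $e\in S$. In that case
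$$f_v\equiv f_{v'}\pmod{y_e}.\tag{1}$$
A *cover* of $\Gamma_S$ is a set of vertices meeting every edge.

Let $w(S)$ list the segments of $S$ by increasing mean centre, each segment in decreasing order. It reverses exactly the links of $S$, and $\overline{w(S)}=w_S$. It reverses no pair lying in distinct non-overlapping chains. Put $g_S=g_{w(S)}$. By Lemma 1,
$$g_SN_{w_S}(I_{w_S})\subset\mathcal M.\tag{2}$$

**Lemma 3.** *For every $w$, the set $U(w)$ is a cover of $\Gamma_{S(w)}$. The minimum size of a cover of $\Gamma_S$ is $\nu(S)$, and $U(w(S))$ attains it.*

*Proof.* Suppose $c_i<c_k<c_j$. An ordering that reverses $\{i,j\}$ must reverse $\{i,k\}$ or $\{k,j\}$. This gives the first claim.

The resonant pairs between two segments $\Delta,\Delta'$ correspond to consecutive intervals of length $\frac12$ on the line of centres. They form a path in $\Gamma_S$ with $\rho=\rho(\Delta,\Delta')$ vertices. These paths are the components of $\Gamma_S$, and a minimum cover of such a path has $\lfloor\rho/2\rfloor$ vertices.

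Say $\Delta$ precedes $\Delta'$ in $w(S)$. The reversed vertices are those whose higher member lies in $\Delta$, and they alternate with the others along the path. If there were more than $\lfloor\rho/2\rfloor$ of them, both end vertices would be reversed. Then the highest and lowest centres of $\Delta$ would exceed those of $\Delta'$, contradicting the order of the segments. ∎

Let $\mathfrak a_S\subset R$ be the ideal generated by all $y^{E\setminus T}f_U$, where $T\subset S$ and $U$ is a cover of $\Gamma_T$. Put $\mathfrak a_{<S}=\sum_{T\subsetneq S}\mathfrak a_T$. A cover of $\Gamma_T$ also covers $\Gamma_{T\setminus e}$. Together with Lemma 3 this gives
$$g_w\in\mathfrak a_{S(w)},\qquad y_i\,\mathfrak a_S\subset\mathfrak a_{S\setminus i}\quad(1\le i\le r).\tag{3}$$

**Lemma 4.**

(a) *$\mathfrak a_S=\bigoplus_{T\subset S}R^Tg_T$ as a vector space.*

(b) *For $e\in S$, write $y_eg_S\equiv h\,g_{S\setminus e}\pmod{\mathfrak a_{<S\setminus e}}$ with $h\in R^{S\setminus e}$. Then $h(0)=1$ if $\nu(S)=\nu(S\setminus e)$, and $h(0)=0$ otherwise.*

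*Proof.* (a) Let $U$ be a cover of $\Gamma_S$. On each path $v_1,\dots,v_\rho$, treat the odd indices $i$ in increasing order. If $v_i\in U$, delete it when $i=\rho$ or $v_{i+1}\in U$, and otherwise replace it by $v_{i+1}$. Every intermediate set is a cover, and we end with the set of even-numbered vertices.

A deletion replaces $f_U$ by a divisor. Suppose a replacement turns $U$ into $U'$ along an edge labelled $e$. Then $U\cap U'$ covers every other edge, so it covers $\Gamma_{S\setminus e}$. By (1),
$$y^{E\setminus S}(f_U-f_{U'})\in R\,y_e\,y^{E\setminus S}f_{U\cap U'}\subset\mathfrak a_{S\setminus e}.$$
Starting from a minimum cover, no deletion occurs. Hence $\mathfrak a_S=Rg_S+\mathfrak a_{<S}$, which equals $R^Sg_S+\mathfrak a_{<S}$ by (3). Spanning follows by induction.

Suppose $\sum h_Tg_T=0$ with $h_T\in R^T$, and choose $T$ maximal with $h_T\neq0$. Reduce modulo $(y_T)$. Every $g_{T'}$ with $T'\not\supset T$ vanishes. But $h_T$ and $g_T$ stay nonzero, since resonant pairs join different chains. This is a contradiction, so the sum is direct.

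(b) Reducing modulo $(y_{S\setminus e})$ gives $f_{U(w(S))}\equiv h\,f_{U(w(S\setminus e))}$. Now reduce modulo $(y_E)$, so that the $x_i$ of each chain $C$ become a single variable $z_C$. Then $h$ becomes
$$\prod_{C<C'}(z_{C'}-z_C)^{m_{CC'}(\nu_{CC'}(S)-\nu_{CC'}(S\setminus e))}.$$
The product is over pairs of chains joined by a resonant pair. Here $m_{CC'}>0$ is the order of vanishing, and $\nu_{CC'}$ is the part of $\nu$ coming from these two chains. Each $\nu_{CC'}$ is a minimum cover size, so it is monotone in $S$. Thus all exponents are nonnegative, and they all vanish exactly when $\nu(S)=\nu(S\setminus e)$. ∎

## 4. Transfer to a smaller group

For a segment $\Delta$ of length $k$ and degree $d$, put
$$L_\Delta=GL_k(\mathbb C)^{\lfloor d/2\rfloor}\times GL_k(\mathbb R)^{d-2\lfloor d/2\rfloor}.$$
Let $L_S$ be the product of the $L_\Delta$ over the segments of $S$, with standard maximal compact subgroup $K_S$. Put $L=L_E$ and $K_L=K_E$. Let $P_S\subset L$ be the upper triangular parabolic with Levi factor $L_S$. Let $F_S$ be the space of $K_L$-finite functions on $P_S\backslash L$. Thus $F_S\cap F_T=F_{S\cup T}$ inside $F_\emptyset$.

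Write an element of $L_\emptyset$ as $(t_1,\dots,t_r)$. Let $\|t_i\|$ be the product of the normalized absolute values of the entries of $t_i$. Let $J=F_\emptyset\otimes R$ be the *unnormalized* induction of $\prod\|t_i\|^{x_i}$ from $P_\emptyset$. Modulo $(y_S)$ this character extends to $P_S$, which gives a submodule
$$J_S=F_S\otimes R/(y_S)\ \subset\ J/(y_S)J .$$

Let $\mathcal C$ be the category of subquotients of finite sums of copies of $J$, as $(\mathfrak l,K_L)$-modules over $R$. Let $\chi$ be the character of $L$ that is $\operatorname{sgn}(\det)^\varepsilon$ on the real factor of each chain of parity $\varepsilon$, and trivial on the complex factors.

**Proposition 5.** *There is an exact $R$-linear functor $\mathcal F$ from $\mathcal C$ to $(\mathfrak g,K)$-modules over $R$ such that:*

(a) *$\mathcal F(J)\cong I$;*

(b) *under this isomorphism, $\mathcal F(J_S)$ is the image of $N_{w_S}$ in $I/(y_S)I$;*

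(c) *$H^q(\mathfrak g,K;\mathcal F(Z)\otimes W)\cong H^{q-\ell(\varphi)}(\mathfrak l,K_L;Z\otimes\chi)$ for $Z\in\mathcal C$.*

*Proof.* Let $M\subset G$ be the standard Levi subgroup with one block $GL_{dk}(\mathbb R)$ for each chain, and let $P$ be its standard parabolic. Then $I=\operatorname{Ind}_P^GI^M$ for a family $I^M$ of representations of $M$.

The group $L$ is the Levi subgroup of a $\theta$-stable parabolic $\mathfrak q=\mathfrak l+\mathfrak u$ of $\mathfrak m_{\mathbb C}$. Let $\mathcal R^j$ be the cohomological induction functors, and put $s_0=\dim(\mathfrak u\cap\mathfrak k)$. In the good range they have the following properties.

- On modules of finite length, $\mathcal R^j=0$ for $j\ne s_0$. The functor $\mathcal R^{s_0}$ takes irreducible modules to nonzero irreducible modules [KV, Theorem 0.50].
- $\mathcal R^{s_0}$ takes a standard module to the standard module on the same Cartan subgroup, with parameter shifted by $\rho(\mathfrak u)$. See [V, Theorem 8.2.4], [KV, §XI.10], or [MR, §10.2].

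For a chain of length $k$ and degree $d$, the corresponding factor of $\mathfrak l_{\mathbb C}$ is $\mathfrak{gl}_k^d$. Choose a character $\xi$ of $L$ so that, after the shift by $\rho(\mathfrak u)$, its infinitesimal character on these $d$ factors consists of the $d$ strings of weights of the chain, in decreasing order. The strings are disjoint, so $J(x)\otimes\xi$ is in the good range for all $x\in i\mathbb R^r$.

Put $\mathcal R(Z)=\mathcal R^{s_0}(Z\otimes\xi)$. For imaginary $x$, both $J(x)$ and $I^M(x)$ are standard modules on the Cartan subgroup $L_\emptyset$, in the form having a unique irreducible submodule. Choose the sign of $\xi$ on each real factor to match the character occurring in $\pi_{i,\infty}$. Then
$$\mathcal R(J(x))\cong I^M(x)\qquad(x\in i\mathbb R^r).\tag{4}$$
Define $\mathcal F=\operatorname{Ind}_P^G\circ\,\mathcal R$.

*Exactness.* For a $K_M$-type $\sigma$, the multiplicity spaces of $\sigma$ in the $\mathcal R^j(Z\otimes\xi)$ are the cohomology of the standard complex
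$$\operatorname{Hom}_{K_L}\big(\textstyle\bigwedge^\bullet(\mathfrak k_M/\mathfrak k_L)\otimes\sigma,\ \operatorname{Sym}(\mathfrak u)\otimes Z\otimes\xi\otimes\bigwedge^{\rm top}\mathfrak u\big).$$
The central element of $\mathfrak l\cap\mathfrak k$ defining $\mathfrak q$ acts on $Z$ by zero and on $\mathfrak u$ with positive eigenvalues. So only finitely many symmetric powers contribute. This is therefore a finite complex of finitely generated $R$-modules, and its formation commutes with base change.

Modulo any power of the maximal ideal of $R$, the module $Z$ has finite length, and the complex has cohomology only in degree $s_0$. Passing to the limit gives the same for $Z$. Hence $\mathcal R$ is exact on $\mathcal C$.

For $Z=J_S$, the complex comes from a finite free complex over $\mathbb C[x]/(y_S)$. Its fibres at imaginary points have cohomology only in degree $s_0$. So on each $K_M$-type, $\mathcal R(J_S)$ comes from an algebraic vector bundle near those points, with fibres $\mathcal R(J_S(x))$.

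*Proof of (a).* Let $\sigma$ be a lowest $K_M$-type of $I^M(0)^\vee$. It has multiplicity one and generates this module. Let $\mathcal O$ be the local ring of $\mathbb C[x]$ at $0$. By (4) and Nakayama's lemma, the families contragredient to $\mathcal R(J)$ and $I^M$ are both quotients of
$$\mathcal O\otimes U(\mathfrak m)\otimes_{U(\mathfrak k_M)}\sigma .$$
An element lies in either kernel exactly when its specializations at generic imaginary points do. By (4) and multiplicity one, the two specialized kernels agree. So the kernels agree, and $\mathcal R(J)\cong I^M$ already over $\mathcal O$.

*Proof of (b).* It suffices to work on $M$. On the subspace $y_S=0$, the operator $N_{w_S}$ is induced from operators on the segments that do not depend on $x$. By (F3), its image is a subbundle induced from twists of fixed irreducible representations. The module $\mathcal R(J_S)$ is also a subbundle.

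Take a very general imaginary point $x$ of this subspace. The isomorphism in (a) specializes at $x$. Both fibres are irreducible, by generic irreducibility of parabolic induction and because $\mathcal R$ preserves irreducibility. So both are the unique irreducible submodule of $I^M(x)$. Such points are Zariski dense, so the subbundles coincide.

*Proof of (c).* Shapiro's lemma and Kostant's theorem [BW, III.3.3] give
$$H^q(\mathfrak g,K;\mathcal F(Z)\otimes W)=H^{q-\ell_1}(\mathfrak m,K_M;\mathcal R(Z)\otimes W_M).$$
Here $W_M$ is the unique Kostant constituent with the required infinitesimal character, twisted by $\delta_P^{1/2}$. Its degree $\ell_1$ is the number of inversions between different chains. The other constituents contribute nothing over $R$, because an element of the centre of the enveloping algebra that separates two infinitesimal characters gives a unit of $R$.

Next use the spectral sequence [V, Theorem 6.3.4]
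$$\operatorname{Ext}^p_{\mathfrak l,K_L}\big(H_j(\mathfrak u,W_M^\vee),\,Z\otimes\xi\otimes\textstyle\bigwedge^{\rm top}\mathfrak u\big)\Rightarrow\operatorname{Ext}^{p+j-s_0}_{\mathfrak m,K_M}(W_M^\vee,\mathcal R(Z)).$$
For the same reason only $j=\dim\mathfrak u$ contributes. There $H_j=(W_M^\vee)^{\mathfrak u}\otimes\bigwedge^{\rm top}\mathfrak u$, and $(W_M^\vee)^{\mathfrak u}=\xi\chi'$ for a character $\chi'$ of $\pi_0(L)$. The degree shift is
$$\dim\mathfrak u-s_0=\tfrac12(\dim M/K_M-\dim L/K_L)=\sum_{\text{chains}}\Big(k\lfloor d^2/4\rfloor+\tbinom k2\tbinom d2\Big).$$
Two members of one chain have $\binom d2$ inversions, so this equals $\ell(\varphi)-\ell_1$.

It remains to show $\chi'=\chi$. Consider the block of a chain of odd degree $d$. Twisting $W_M$ by $\operatorname{sgn}(\det)$ on this block changes $\chi'$ on its real factor. For the twist that makes $\chi'$ trivial there, the constants in $J(0)$ show that this block of $I^M(0)$ has nonzero cohomology.

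Apply Kostant's theorem once more, down to the Levi subgroup $\prod GL_{d_i}(\mathbb R)$. Let $\pi_i$ belong to the chain. The element $-1\in GL_d(\mathbb R)$ acts trivially on $\pi_{i,\infty}$. So, for this twist, it must act trivially on the Kostant constituent.

For the untwisted $W$, it acts on that constituent by $(-1)^b$, where, with $p=d_1+\dots+d_{i-1}$,
$$b=-dc_i-\sum_{j=1}^d\Big(\tfrac{n+1}2-p-j\Big)+d(n+1)=d\Big(\tfrac{n+d}2-c_i+1+p\Big)\equiv\varepsilon_i\pmod 2.$$
Hence the twist is needed exactly when $\varepsilon_i=1$. That is, $\chi'=\chi$. ∎

Define
$$\mathcal J=\sum_SF_S\otimes\mathfrak a_S=\bigoplus_SF_S\otimes R^Sg_S\ \subset\ J,$$
where the equality is Lemma 4(a).

**Proposition 6.** *$\mathcal J$ is a submodule of $J$, and $\mathcal F(\mathcal J)=\mathcal M$.*

*Proof.* Let $J^S$ be the submodule of those $f\in J$ with $f\bmod y_e\in J_{\{e\}}$ for all $e\in S$. Expanding $f$ in monomials in $y$ shows that
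$$J^S=\sum_{T\subset S}F_T\otimes y^{S\setminus T}R.\tag{5}$$
By (3) and (5), $\mathcal J=\sum_S\mathfrak a_SJ^S$. So $\mathcal J$ is a submodule.

By Lemma 1 and Proposition 5(b), $N_w(I_w)\subset\mathcal F(J^{\{e\}})$ for each $e\in S(w)$. Exact functors preserve intersections, so $N_w(I_w)\subset\mathcal F(J^{S(w)})$. Since $g_w\in\mathfrak a_{S(w)}$, we get $\mathcal M\subset\mathcal F(\mathcal J)$.

Conversely, put $\mathcal J_p=\sum_{|S|\le p}\mathfrak a_SJ^S$, and assume inductively that $\mathcal F(\mathcal J_{p-1})\subset\mathcal M$. Let $|S|=p$. Reduction modulo $(y_S)$ maps $J^S$ onto $J_S$. Its kernel is the sum of the terms $T\subsetneq S$ in (5), and by (3) multiplication by $g_S$ sends this kernel into $\mathcal J_{p-1}$.

By Proposition 5(b), the submodule $N_{w_S}(I_{w_S})$ of $\mathcal F(J^S)$ maps onto $\mathcal F(J_S)$. Hence, using (2),
$$g_S\mathcal F(J^S)\subset g_SN_{w_S}(I_{w_S})+\mathcal F(\mathcal J_{p-1})\subset\mathcal M .$$
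Finally $\mathcal J_p=\mathcal J_{p-1}+\sum_{|S|=p}g_SJ^S$ by Lemma 4(a). This completes the induction. ∎

## 5. Proof of Theorem A

By (F1) and Propositions 2, 5 and 6, it suffices to prove
$$H^*(\mathfrak l,K_L;\mathcal J\otimes\chi)\cong H^*(\mathcal K(\varphi)).\tag{6}$$

**The cochain complex.** Let $B_S=C^*(\mathfrak p_S,K_S;\chi)$. Since $\mathfrak p_S/\mathfrak k_S=\mathfrak l/\mathfrak k_L$, restriction makes $B_S$ a subcomplex of $B_T$ for $T\subset S$. Define one-forms $\eta_i$ by
$$\sum_i x_i\,d\log\|t_i\|=\sum_i y_i\eta_i .$$
Thus $\eta_i$ is the sum of the $d\log\|t_j\|$ over the $j\ge i$ in the chain of $i$. It extends to a character of $\mathfrak p_S$ whenever $i\notin S$.

By Frobenius reciprocity, $C^*(\mathfrak l,K_L;J\otimes\chi)$ is $B_\emptyset\otimes R$ with differential $d+\sum y_i\eta_i\wedge$. Cochains with values in $F_S$ correspond to $B_S$. So the complex of $\mathcal J\otimes\chi$ is
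$$\sum_S B_S\otimes\mathfrak a_S=\bigoplus_SB_S\otimes R^Sg_S .$$
On $B_S\otimes\mathfrak a_S$ its differential is
$$b\otimes g\ \mapsto\ db\otimes g+\sum_{i=1}^r(\eta_i\wedge b|_{S\setminus i})\otimes y_ig.\tag{7}$$
By (3), the $i$-th term lies in $B_{S\setminus i}\otimes\mathfrak a_{S\setminus i}$.

**Passing to Levi subgroups.** Let $\Omega_S=C^*(\mathfrak l_S,K_S;\chi)$, which has zero differential. The restriction maps $B_S\to\Omega_S$ are compatible with shrinking $S$ and with the $\eta_i$. They are quasi-isomorphisms. Indeed, the centre of $\mathfrak l_S$ has no invariants in the positive exterior powers of the nilradical. So inflation $\Omega_S\to B_S$ is a quasi-isomorphism, and restriction is its left inverse.

Let $X$ be the quotient of $\bigoplus_S\Omega_S\otimes\mathfrak a_S$ by the relations $b\otimes g=b|_T\otimes g$, for $T\subset S$, $b\in\Omega_S$ and $g\in\mathfrak a_T$. Formula (7) makes $X$ a complex. By Lemma 4(a),
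$$X=\bigoplus_S\Omega_S\otimes R^Sg_S.$$
The same construction with $B_S$ in place of $\Omega_S$ gives the complex of $\mathcal J\otimes\chi$. So restriction defines a chain map from that complex to $X$.

Filter both complexes by $|S|$. On the graded piece of $S$, the map is $B_S\otimes R^S\to\Omega_S\otimes R^S$, with differentials $d+\sum_{i\notin S}y_i\eta_i\wedge$. This is a map of finite free $R^S$-complexes that is a quasi-isomorphism modulo the maximal ideal. Hence it is a quasi-isomorphism, and $X$ computes the left side of (6).

**The extra grading.** The space $\Omega_S$ consists of the $\chi$-equivariant forms on a product of spaces of positive definite Hermitian or real symmetric matrices $Y$. These forms are classically known, being the cohomology of $U(k)$ and $U(k)/SO(k)$.

- For $GL_k(\mathbb C)$ they form the exterior algebra on $\operatorname{tr}(Y^{-1}dY)^{2j-1}$, for $1\le j\le k$.
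- For $GL_k(\mathbb R)$ the same holds with only odd $j$.
- The forms for $GL_k(\mathbb R)$ twisted by $\operatorname{sgn}(\det)$ vanish for odd $k$. For even $k$ they form a free module on the Pfaffian (Euler) form.

On block diagonal matrices, traces are additive and the Pfaffian is multiplicative. Take the traces with $j\ge2$ as the generators $\beta,\gamma$. Take differences of the forms $d\log\det Y$ on the factors of $L_\Delta$ as the generators $\alpha$. Then
$$\Omega_S=\textstyle\bigwedge(\eta_i:i\notin S)\otimes A_S,$$
and restriction to $S\setminus e$ fixes the $\eta_i$ and acts on $A_S$ by $\mathrm{cut}_e$.

In particular, both (7) and the relations defining $X$ preserve the degree in $A_S$. So $X$ is a direct sum of filtered subcomplexes $X(a)$, indexed by this degree $a$.

**The spectral sequence.** The graded piece of $S$ is $A_S$ tensored with the Koszul complex of the variables of $R^S$. Its cohomology is $\eta_S\otimes A_S\otimes g_S$. By (7) and Lemma 4(b), the first page with its differential $d_1$ is exactly $\mathcal K(\varphi)$.

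In $X(a)$, the term of $S$ on this page lies in the single degree $a+r-|S|$. The differential $d_j$ lowers $|S|$ by $j$ and raises the degree by one. So $d_j=0$ for $j\ge2$. This proves (6) and Theorem A. ∎

## 6. Proof of Theorem B, and examples

*Proof of Theorem B.* If $\nu(E)=0$, then $\nu$ vanishes identically, and $\mathcal K(\varphi)$ is the tensor product of the complexes of its chains. Fix the degree and parity of a chain.

Let $\Lambda_j$ be the exterior algebra on the duals of the generators $\alpha,\beta,\gamma$ that exist in length $j$, and put $\Lambda_0=\mathbb C$. The duals of the cutting maps are the multiplication of the algebra
$$\mathbf A=\bigoplus_jt^j\Lambda_j,\qquad t\text{ central}.$$
When $\varepsilon=1$ only even $j$ occur, and $t^j$ is dual to $\mathrm{Pf}_j$. The dual of the complex of a chain of length $k$ is the length $k$ part of the reduced bar complex of $\mathbf A$. So we need the Poincaré series $\Pi(s,u)$ of $\operatorname{Tor}^{\mathbf A}(\mathbb C,\mathbb C)$, where $s$ records length and $u$ total degree.

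Let $T=t$ if $\varepsilon=0$ and $T=t^2$ if $\varepsilon=1$. This is a central non-zero-divisor, with series $\tau$. Since $\Lambda_i\Lambda_j\subset\Lambda_{\max(i,j)}$, we have $\mathbf A_+^2\subset T\mathbf A$. Consider
$$0\to T\mathbf A\to\mathbf A_+\to\mathbf A_+/T\mathbf A\to0 .$$
The first module is free, and the last is a trivial module with series $Q$. The element $T$ is indecomposable, so the connecting maps on Tor vanish. Since $\operatorname{Tor}_{i+1}(\mathbb C,\mathbb C)=\operatorname{Tor}_i(\mathbf A_+,\mathbb C)$, we obtain $\Pi=1+u(\tau+Q\Pi)$. ∎

For chains of characters, put $p_k=\prod(1+u^{2j-1})$, the product over odd $j$ with $3\le j<k$. With sums over odd $k\ge3$, the series for $\varepsilon=0$ and $\varepsilon=1$ are
$$\frac{1+su}{1-\sum s^ku^{2k}p_k}\qquad\text{and}\qquad\frac{1+s^2u^3}{1-\sum s^{k+1}u^{3k+1}p_k}.\tag{8}$$
For trivial coefficients this is the summand studied in [F2]. The denominator of the first series corresponds to the tensor algebra considered in [BCGP].

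**A central value seen by Betti numbers.** Let $f$ be a cuspidal eigenform of weight $2j+4$. Take $\lambda=(j,0,0,-j)$ and $\varphi=\{|\cdot|^{-1/2},|\cdot|^{1/2},\pi_f\}$. Then $\ell(\varphi)=3$, $\varepsilon=0$, and $\mathcal K(\varphi)$ is $\mathbb C\to\mathbb C$ in degrees $2,3$.

So $\varphi$ contributes nothing to $H^*(GL_4(\mathbb Z),V_\lambda)$ if $L(\frac12,\pi_f)\ne0$. Otherwise it contributes one class in each of the degrees $4$ and $5$. Ash, Gunnells and McConnell [AGM] observed the analogous phenomenon numerically at prime level.

**Trivial coefficients.** For $n\le23$, all supports can be listed from [CL, Theorem F]. For $n\le11$ only characters occur (compare [GG]), so these cases also follow from [F2]. Formula (8) gives the following degrees for $H^*(SL_n(\mathbb Z),\mathbb Q)$, with multiplicities as exponents.

| $n$ | degrees |
|---|---|
| 8 | $0,5,7,9,12^2,14,15^2,16^2,17,20^2,21$ |
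| 9 | $0,5,9,13,14,18,22,23^2,27^2,28^2$ |
| 10 | $0,5,9^2,13,14^2,16,18^2,21^3,22^2,23,24^2,25^2,26^2,27^2,29^2,30^5,31,32,35^3,36^2$ |

At $n=12$ the cusp form of weight $12$ enters. Its central value is nonzero, because the form is positive on the imaginary axis. Write $B_n^q$ for the part given by (8). Theorems A and B give
$$H^q(SL_{12}(\mathbb Z))\cong B^q_{12}\oplus H^{q-11}(SL_{10}(\mathbb Z)),$$
$$H^q(SL_{13}(\mathbb Z))\cong B^q_{13}\oplus H^{q-23}(GL_{10}(\mathbb Z))^{2}\oplus H^{q-21}(SL_9(\mathbb Z)).$$

**Checks.** For $n=3$, Theorem A reproduces the nine cases of [BHHM, Theorem 15]. The two formulas above give Euler characteristics $2-2=0$ and $1-2+1=0$. This agrees with Horozov's theorem [H1] that the Euler characteristic vanishes for $n>10$.

## 7. The top degrees

Let $V_\lambda$ be a power of $\det$, so that the weights are $n$ consecutive numbers. Say that a class in $H^j(\mathcal K(\varphi))$ has *excess* $\ell(\varphi)+j-2n$. By Theorem A, classes of excess $i-n$ correspond to cohomological degree $\binom n2-i$.

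**Proposition 7.** *If $\varphi$ has a member of degree at least $2$, then every class in $H^*(\mathcal K(\varphi))$ has excess at least $2$.*

Counting weights against the bounds of [CL], as we now do, is also the strategy of [D].

*Proof.* Let $\mathcal P$ be the set of members of degree at least $2$. Suppose there are $n_0$ characters, forming $t_0$ chains, and that $\mathcal P$ forms $t_1$ chains. For $\pi\in\mathcal P$, put $z(\pi)=1$ if $L(\frac12,\pi^\circ)=0$, and $z(\pi)=0$ otherwise.

Call a link between characters *special* if it labels an edge of $\Gamma_E$. Its midpoint is then the centre of some $\pi\in\mathcal P$ with $z(\pi)=1$. So the number $z$ of special links is at most $\sum z(\pi)$.

*Step 1: $H^j(\mathcal K(\varphi))=0$ for $j<2n_0-t_0-2z+t_1$.* Removing a non-special link between characters never changes $\nu$. Filter $\mathcal K(\varphi)$ by the number of all other links in $S$. The graded complex is a sum of complexes $Y\otimes\mathcal K'$. Here $Y$ comes from $\mathcal P$ and lies in degrees $\ge t_1$. The factor $\mathcal K'$ is obtained from the complex of the character chains, with $\nu=0$, by prescribing for each special link whether it lies in $S$.

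By (8), a character chain of length $k$ has cohomology only in degrees $\ge2k-1$. With nothing prescribed, the lower bound is therefore $2n_0-t_0$. Prescribing that a link is absent gives a subcomplex, in which one chain is cut in two. This lowers the bound by $1$. Prescribing that it is present gives the quotient by this subcomplex, which lowers the bound by at most $2$. Induction on the number of prescribed links proves the claim.

*Step 2: counting inversions.* For $\pi\in\mathcal P$, consider pairs consisting of an arc of $\pi$ and a weight of another member lying inside that arc. Let $\Phi$ be their number, and let $\Phi_0$ count those where the other member is a character.

In each such pair, the weight forms an inversion with one end of the arc. An inversion arises in this way at most twice, and at most once if it involves a character. Thus
$$\ell(\varphi)\ge\sum_{\pi\in\mathcal P}\Big(\lfloor d^2/4\rfloor+\tfrac12(\Phi+\Phi_0)\Big).$$

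*Step 3: counting chains.* Let $h(\pi)$ be the number of non-maximal weights $a$ of $\pi$ such that $a+1$ is the weight of a character. Then $h(\pi)\le\min(d-1,\Phi_0)$.

All character chains but at most one start immediately after a weight of some $\pi\in\mathcal P$, and that $\pi$ must be the top member of its chain. At most $t_1$ of them start after a maximal weight. So $t_0\le1+t_1+\sum h(\pi)$.

Combining the three steps, every class has excess at least $-1+\sum_{\pi\in\mathcal P}b(\pi)$, where
$$b(\pi)=\lfloor d^2/4\rfloor-2d+\tfrac12(\Phi+\Phi_0)-h(\pi)-2z(\pi).$$

*Step 4: estimating $b(\pi)$.* Let $\mu$ be the length of the outer arc of $\pi$. Then $\Phi\ge\mu+1-d$. Using $h(\pi)\le\frac12(\Phi_0+d-1)$, we get
$$b(\pi)\ge\lfloor d^2/4\rfloor-3d+1+\mu/2-2z(\pi).\tag{9}$$
If $\mu\ge23$, the right side is at least $3/2$, because $\lfloor d^2/4\rfloor-3d\ge-9$. By [CL, Theorem F], the only other possibilities are these.

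| $d$ | $\mu$ | lower bound for $b(\pi)$ |
|---|---|---|
| 2 | 11 | $3/2$, by (9) with $z(\pi)=0$ |
| 2 | 15, 17, 19, 21 | $3/2$, by (9) |
| 3 | 22 | $3$, by (9) |
| 4 | 21 | $3/2$, by (9) |
| 4 | 19 | $7/2$, since the arcs have lengths $19$ and $7$, so $\Phi=22$ |

So the excess is at least $2$ whenever $|\mathcal P|\ge2$.

If $\mathcal P=\{\pi\}$, then $\Phi_0=\Phi$, and
$$b(\pi)\ge\lfloor d^2/4\rfloor-4d+2+\mu-2z(\pi).$$
This is at least $6$ in each case of the table. It is also at least $6$ for $\mu\ge23$, since $\lfloor d^2/4\rfloor-4d\ge-16$. ∎

*Proof of Theorem C.* By Proposition 7, only the support consisting of $n$ characters contributes in excess at most $1$. It is a single chain with $\ell(\varphi)=0$. It has $\varepsilon=0$ for the coefficients $\det^{n-1}$, and $\varepsilon=1$ for $\det^n$.

In the first series of (8), the term $su$ has excess $-1$ and the terms $s^ku^{2k}$ have excess $0$. All other terms of the sum in the denominator have excess at least $5$. This gives $\delta_{n-1}$ classes of excess $-1$, $\delta_n$ classes of excess $0$, and no others of excess at most $1$.

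In the second series, $s^2u^3$ has excess $-1$ and $s^4u^{10}$ has excess $2$. All other terms of the sum in the denominator have excess at least $4$. For $n\ge3$, the only class of excess at most $1$ is therefore $s^6u^{13}$, which has excess $1$. ∎

*Proof of Corollary D.* The inflation isomorphism of [BCGP, §1.3], together with Borel–Serre duality, says that
$$\dim H^{D-j}(GL_n(\mathbb Z),{\det}^{n-1})=\dim W_0H_c^j(\mathcal A_n)+\dim W_0H_c^{j-1}(\mathcal A_{n-1}).$$
By the preceding proof, for every $n\ge1$ the left side is $0$ for $j=2n+1$ and $\delta_n$ for $j=2n$. The first value gives $W_0H_c^{2g+1}(\mathcal A_g)=0$ for all $g$. The second then gives $\dim W_0H_c^{2g}(\mathcal A_g)=\delta_g$.

This is the dimension of the genus $g$ part of the tensor algebra, so the embedding of [BPP] is onto. Its generators are primitive. Hence the primitive elements form the free Lie algebra on them, which [BPP] identify with the motivic Lie algebra. ∎
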